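\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\def\bbR{{\mathbb R}}
\def\bbZ{{\mathbb Z}}
\def\bbE{{\mathbb E}}
\def\bbP{{\mathbb P}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\cX{{\mathcal X}}
\def\rH{{\mathrm H}}
\def\rI{{\mathrm I}}

\begin{document}


\title[$L^2$ restriction to quadratic surfaces]
{Model surfaces and $L^2$ restriction to quadratic surfaces of any codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the critical Stein--Tomas exponent of every quadratic $k$-surface in $\bbR^d$: it is the one predicted by Knapp examples. The same argument shows that every model surface with $k(k+3)\geq 2d$ has the best possible $L^2$ restriction exponent.
\end{abstract}

\maketitle

Let $S=\{(v;\Phi(v))\}$ be the graph of a smooth map $\Phi:\bbR^k\to\bbR^l$ and put $d=k+l$. Let $\mu$ be the measure on $S$ induced by $\chi(v)\,dv$, where $\chi\geq0$ is a nonzero smooth function of compact support. The curvature of $S$ shows itself in convolution estimates
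\begin{equation}\label{conv}
\|\mu\ast f\|_{L^{p'}(\bbR^d)}\leq C\,\|f\|_{L^p(\bbR^d)}
\end{equation}
and in adjoint restriction estimates of Stein--Tomas type,
\begin{equation}\label{ST}
\|\widehat{f\,d\mu}\|_{L^q(\bbR^d)}\leq C\,\|f\|_{L^2(\mu)}.
\end{equation}
Testing either inequality on a bump function adapted to a parallelepiped $P$ (a Knapp example) gives Oberlin's condition (\cite{O3})
\begin{equation}\label{box}
\mu(P)\leq C\,|P|^{\theta},
\end{equation}
with $\theta=\frac2p-1$ in the first case and $\theta=\frac2q$ in the second. Small caps force $\theta\leq k/(2d-k)$. When $k(k+3)\geq2d$, the {\it model surfaces} of \cite{O1} are those for which \eqref{conv} holds whenever $\frac2p-1<k/(2d-k)$ and $p\leq 2$. They have since been characterized by Gressman (\cite{G2}, \cite{G3}; see also \cite{G1}). One would like to know whether such surfaces also satisfy the best possible estimates \eqref{ST} and, more generally, whether \eqref{box} is the only obstruction to \eqref{ST}. Sharp restriction estimates are available for several classes of surfaces.

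\noindent{\bf Examples:}

(i) hypersurfaces with a given number of nonvanishing principal curvatures (see \cite{T}, \cite{Stein}, \cite{Gr});

(ii) surfaces of finite type in $\bbR^3$ (see \cite{IM});

(iii) classes of quadratic surfaces of codimension two (see \cite{C}, and \cite{DMV} for a recent account);

(iv) quadratic surfaces for which a suitable negative power of $|\det D^2(t\cdot\Phi)|$ is integrable over $|t|=1$ (see \cite{M});

(v) various special quadratic surfaces (see, e.g., \cite{BL}, \cite{O2}, \cite{CMP}).

\noindent For general quadratic surfaces the sharp decoupling inequalities are known (\cite{GOZZ}), but they do not determine the range of \eqref{ST}. The classical approach to \eqref{ST} through the decay of $\widehat\mu$ also meets an obstacle: as an example below shows, $\det D^2(t\cdot\Phi)$ can vanish identically on a surface which is as curved as possible. Our purpose is to find the critical exponent in \eqref{ST} for all quadratic surfaces.

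For $t\in\bbR^l$ put $\Phi_t=t\cdot\Phi$ and let $Q_v(t)$ be the Hessian of $\Phi_t$ at $v$. Suppose $Q$ is any linear map from $\bbR^l$ to the symmetric $k$ by $k$ matrices. We call nonnegative numbers $\alpha_1,\dots,\alpha_k$, $\beta_1,\dots,\beta_l$ {\it admissible weights} for $Q$ if there are bases $e_1,\dots,e_k$ of $\bbR^k$ and $u_1,\dots,u_l$ of $\bbR^l$ such that
\begin{equation}\label{weights}
e_a\cdot Q(u_j)e_b=0\quad\text{whenever}\quad\beta_j>\alpha_a+\alpha_b .
\end{equation}
Let $\gamma(Q)$ be the least $\gamma\leq\infty$ such that $\sum\beta_j\leq\gamma\sum\alpha_a$ for all admissible weights. Always $\gamma(Q)\geq2l/k$, and $\gamma(Q)$ is finite exactly when $Q$ is injective. It is then rational, being the largest of the values of finitely many linear programs with integer coefficients.

\noindent{\bf Theorem.} {\it Let $\Gamma=\sup\{\gamma(Q_v):v\in\operatorname{supp}\chi\}$. Then \eqref{ST} holds for every $q>2+2\Gamma$. If the components of $\Phi$ are quadratic forms, so that $Q_v=Q$ is constant, then \eqref{box} fails for $\theta>1/(1+\gamma(Q))$, and so \eqref{ST} fails for $q<2+2\gamma(Q)$.}

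\noindent{\bf Corollary.} {\it {\rm(a)} On a quadratic surface, \eqref{box} implies \eqref{ST} for all $q>2/\theta$. In particular, \eqref{conv} with $p<2$ implies \eqref{ST} for all $q>2p/(2-p)$.

{\rm(b)} Let $\Phi$ be smooth and $G\subset\bbR^k$ open. Then \eqref{ST} holds for all $q>2(2d-k)/k$ and all $\chi$ supported in $G$ if and only if $\gamma(Q_v)=2l/k$ for all $v\in G$. This is so whenever $k(k+3)\geq2d$ and the graph over $G$ is a model surface.}

At $q=2+2\Gamma$ we obtain \eqref{ST} only on balls of radius $R$ and with a factor $R^\epsilon$. The endpoint itself is not settled here.

For an example take $k=9$, $l=3$ and
$$
\Phi(y,y',z)=y\times y'+2^{-1/2}(z_1^2,z_2^2,z_3^2),\qquad y,y',z\in\bbR^3 .
$$
Every $Q(t)$ has rank at most $7$. The Gram--Schmidt process, run in the order of increasing $\alpha_a$ and of decreasing $\beta_j$, preserves \eqref{weights}, so the bases there may be taken orthonormal. The numbers $(e_a\cdot Q(u_j)e_b)^2$ then have sum $6$ for each fixed $j$ and sum $2$ for each fixed $a$. Averaging $\beta_j\leq\alpha_a+\alpha_b$ against them gives $\gamma(Q)=2/3=2l/k$. Thus \eqref{ST} holds for $q>10/3$.

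The proof follows a large value of $\widehat{f\,d\mu}$ back through wave packets of increasing length and measures the resulting random path by entropy. Several of its tools are borrowed. Local entropy averages come from \cite{HS}. Lemma 3 is the Harder--Narasimhan construction (\cite{HN}; compare the critical subspaces of \cite{BCCT}). Lemma 1 is proved by the kind of iteration used for fractal uncertainty principles (\cite{DJ}, \cite{BD}), and the differentiation in Lemma 4 is familiar from the theory of spaces of singular matrices (\cite{F}).

\medskip
\noindent{\it Proof of theorem and corollary:} We dispose of the necessary conditions first. Take admissible weights for $Q_v$, where $\chi(v)>0$. If $\Phi$ is quadratic, \eqref{weights} shows that the part of $S$ over $v+\{\sum c_ae_a:|c_a|\leq\delta^{\alpha_a}\}$ lies in a parallelepiped of volume $O(\delta^{\sum\alpha_a+\sum\beta_j})$. Letting $\delta\to0$ in \eqref{box} gives
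\begin{equation}\label{nec}
\sum\alpha_a\geq\theta\Big(\sum\alpha_a+\sum\beta_j\Big),
\end{equation}
and hence $\theta(1+\gamma(Q))\leq1$. For general $\Phi$, replace the weights by $\alpha_a+L$ and $\beta_j+2L$ with $L=\max\beta_j$. The cubic terms are then harmless, so \eqref{nec} holds for the new weights. As $\theta\to k/(k+2l)$ the number $L$ drops out and we get $\gamma(Q_v)\leq2l/k$. Thus everything will follow from the first assertion of the theorem.

To prove it we may assume that $\Gamma<\infty$ and that $\Phi$ has compact support. Put $q=2+2\Gamma$, $e(z)=e^{2\pi iz}$, and
$$
Ef(x,t)=\int_{\bbR^k}e\big(x\cdot v-\Phi_t(v)\big)f(v)\,dv .
$$
It is enough to show that, for every $\epsilon>0$,
\begin{equation}\label{local}
\|Ef\|_{L^q(B(0,R))}\leq C_\epsilon R^\epsilon\|f\|_2\qquad(R\geq 1,\ \operatorname{supp}f\subset\operatorname{supp}\chi).
\end{equation}
Indeed, following \cite{T}, cut $\widehat\mu$ smoothly into pieces supported where $|(x,t)|\sim2^j$. Convolution with the $j$th piece is local at scale $2^j$, and its multiplier is an average of translates of $\mu$ or of its reflection. By \eqref{local} it has norm $O(2^{2j\epsilon})$ from $L^{q'}$ to $L^q$. Since each $Q_v$ is injective, van der Corput's lemma shows that it has norm $O(2^{-j/2})$ from $L^1$ to $L^\infty$. Interpolating and summing gives \eqref{ST} for all exponents above $q$.

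Suppose then that \eqref{local} fails. There is $\eta>0$ such that, for any fixed integer $m$, there are arbitrarily large integers $N$ and functions $f$ supported in $\operatorname{supp}\chi$ with
$$
\|f\|_2=1,\qquad\|Ef\|_{L^q(B(0,R))}\geq R^\eta,\qquad R=2^{2mN}.
$$
We will deduce that $2q\eta m\leq4l+1$, which is false for large $m$. Constants may depend on $\Phi$, $\chi$ and $m$, but not on $N$ or on the parameters $w$, $w_0$ below.

We start with some notation. Logarithms are to base $2$, and $[z]_j=2^j\lfloor2^{-j}z\rfloor$, taken coordinatewise. For finitely valued random variables $X,F$, let $\iota(X|F)$ be $-\log\bbP(X=x|F=y)$ evaluated at $(x,y)=(X,F)$. Its mean is the conditional entropy $\rH(X|F)$. Mutual information is denoted by $\rI$. A {\it system} $(Y;G)$ consists of a random vector $Y$ and a random variable $G$. Given a system, a matrix $\Pi$, and integers $j$ and $w\geq1$, put
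$$
Z_j(\Pi)=\big[\Pi[Y]_j\big]_j,\qquad\iota_j^w(\Pi)=\iota\big(Z_j(\Pi)\,\big|\,G,[Y]_{j+w}\big).
$$
If $(\Pi,\Pi')$ is the matrix made of the rows of $\Pi$ and $\Pi'$, we also put
$$
\iota_j^w(\Pi|\Pi')=\iota_j^w(\Pi,\Pi')-\iota_j^w(\Pi')=\iota\big(Z_j(\Pi)\,\big|\,G,[Y]_{j+w},Z_j(\Pi')\big)\geq0 .
$$
In our probability spaces every point will have mass at least $2^{-CN}$. Since $\iota_j^w(\Pi)\leq\iota_j^w(\mathrm{Id})$ and the latter telescope, the sum of $\iota_j^w(\Pi)$ over a residue class of $j$ modulo $w$ is $O(N)$. Since $\bbE\,\iota_j^w(\Pi)=O(w)$, the sum over any prescribed $o(N)$ values of $j$ is $o(N)$ in probability.

Choose a real $\varphi\in C_c^\infty((-1,1)^k)$ with $\sum_{z\in\bbZ^k}\varphi(\cdot-z)^2=2^{-k}$. For $0\leq i\leq m$, a {\it packet of level} $i$ is a triple
$$
\Theta=(t,y,v)\in2^{2iN}\bbZ^l\times2^{iN-1}\bbZ^k\times2^{-iN}\bbZ^k,
$$
and we associate with it the function
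$$
\varphi_\Theta(\zeta)=2^{ikN/2}\varphi\big(2^{iN}(\zeta-v)\big)\,e\big(\Phi_t(\zeta)-y\cdot\zeta\big).
$$
For fixed $i$ and $t$ these functions form a Parseval frame. We will construct random packets $\Theta_i=(t_i,y_i,v_i)$ of level $i$, with $t_i=[t_0]_{2iN}$ and with
$$
a_i:=|\langle f,\varphi_{\Theta_i}\rangle|\geq2^{-CN}.
$$

If $\Theta=(t,y,v)$ has level $0$ and $[t']_0=t$, then $E\varphi_\Theta(x,t')$ decays rapidly in $|x-y|$. Hence $R^{q\eta}\lesssim1+\sum|\langle f,\varphi_\Theta\rangle|^q$, where the sum is over packets of level $0$ with $|t|,|y|\leq2R$. Take $\Theta_0$ uniformly distributed on those terms for which $|\langle f,\varphi_\Theta\rangle|\sim\lambda$. By pigeonholing, $\lambda\geq2^{-CN}$ can be chosen so that
\begin{equation}\label{start}
\rH(\Theta_0)+q\log\lambda\geq2q\eta mN-o(N).
\end{equation}

Suppose that $\Theta_0,\dots,\Theta_{i-1}$ have been defined. Put
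$$
L_i=(t_{i-1},v_{i-1},[y_{i-1}]_{iN}).
$$
For the system $(y_{i-1};t_{i-1},v_{i-1})$ consider the countably many bounded quantities
\begin{equation}\label{stats}
N^{-1}\sum_{j\in NI,\ j\equiv j_0\ (\mathrm{mod}\ w)}\iota_j^w(\Pi),
\end{equation}
where the interval $I$ and the matrix $\Pi$ are rational. List them in a fixed order. Let $K_i$ consist of $L_i$, the integer parts of $\log a_{i-1}$ and of $\iota(\Theta_{i-1})$, and the first $\lfloor\log N\rfloor$ of the quantities \eqref{stats} rounded to multiples of $1/\log N$. Thus $K_i$ is a function of $\Theta_{i-1}$ which takes $2^{o(N)}$ values once $L_i$ is given.

Fix a value of $K_i$, and let $\cX$ be the set of values of $\Theta_{i-1}$ which produce it. On $\cX$ we have $a_{i-1}\sim a$, say. So there is a combination $g$ of the $\varphi_{\Theta'}$, $\Theta'\in\cX$, with unimodular coefficients and with $\langle f,g\rangle\sim a|\cX|$. Write
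$$
\langle f,g\rangle=\sum\langle f,\varphi_\Theta\rangle\langle\varphi_\Theta,g\rangle,
$$
summing over the packets $\Theta=(t_i,y,v)$ of level $i$. The supports of the packets and integration by parts show that, for a suitable quantity $o(N)$, we may discard all terms except those with
\begin{equation}\label{near}
|v-v_{i-1}|\lesssim2^{-(i-1)N},\qquad\big|[y_{i-1}]_{iN}-y-\nabla\Phi_{t_{i-1}-t_i}(v)\big|\leq2^{iN+o(N)}.
\end{equation}
Among these, pigeonholing gives a set $\cV$ on which $|\langle f,\varphi_\Theta\rangle|\sim a'\geq2^{-CN}$, on which $|\langle\varphi_\Theta,g\rangle|$ is constant up to a factor $2$, and for which
$$
\sum_{\Theta\in\cV}|\langle f,\varphi_\Theta\rangle\langle\varphi_\Theta,g\rangle|\gtrsim N^{-2}a|\cX|.
$$
Given $\Theta_0,\dots,\Theta_{i-1}$, let $\Theta_i$ be uniformly distributed on $\cV$. Define a function of $K_i$ by
$$
D_i=\log\frac{a'^{\,2}|\cV|}{a^2|\cX|}.
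$$
For every $\cV'\subset\cV$ the Cauchy--Schwarz inequality gives
\begin{equation}\label{opnorm}
\Big\|\big(\langle\varphi_\Theta,\varphi_{\Theta'}\rangle\big)_{\Theta\in\cV',\,\Theta'\in\cX}\Big\|_{\ell^2\to\ell^2}\gtrsim N^{-2}\,2^{-D_i/2}\,\frac{|\cV'|}{|\cV|}.
\end{equation}
The norm is at most $1$, so $D_i\geq-o(N)$. Clearly $D_i\leq CN$. This finishes the construction.

Now put
$$
H_0=\rH(\Theta_0|t_0),\qquad M_i=\rI(\Theta_i;t_{i-1}|t_i),\qquad\kappa_i=\rH(t_{i-1}|\Theta_i),
$$
$$
\Lambda=H_0+\sum_{i=1}^m(M_i+\bbE D_i).
$$
By \eqref{near}, $\rH(K_i|\Theta_i,t_{i-1})=o(N)$. Therefore
\begin{align*}
\rH(\Theta_{i-1}|t_{i-1})&=\rH(K_i|t_{i-1})+\bbE\log|\cX|+O(1),\\
\rH(\Theta_i|t_i)-M_i=\rH(\Theta_i|t_{i-1})&=\rH(K_i|t_{i-1})+\bbE\log|\cV|+o(N).
\end{align*}
So $M_i+\bbE D_i$ is, up to $o(N)$, the increment from $i-1$ to $i$ of $\rH(\Theta_i|t_i)+\bbE\log a_i^2$. That expression is at most $0$ by Jensen's inequality and Parseval's identity. Hence $\Lambda\leq-\log\lambda^2+o(N)$. Also
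$$
\rH(\Theta_0)=H_0+\sum(M_i+\kappa_i)+O(1)\leq\Lambda+\sum\kappa_i+o(N).
$$
Since $q=2+2\Gamma$, \eqref{start} yields $2q\eta mN\leq\sum\kappa_i-\Gamma\Lambda+o(N)$. Thus the theorem will follow from
\begin{equation}\label{main}
\liminf_{N\to\infty}N^{-1}\Big(\sum_{i=1}^m\kappa_i-\Gamma\Lambda\Big)\leq4l+1 .
\end{equation}

To prove \eqref{main} we will turn the $\kappa_i$ into weights $\beta_j$ and $\Lambda$ into weights $\alpha_a$. The only further Fourier analysis required is an upper bound to set against \eqref{opnorm}. For an orthonormal basis of $\bbR^k$, let $\Pi_r$ be the $r$th coordinate, and let $\Pi_{<r}$ and $\Pi_{>r}$ collect the earlier and the later coordinates. In the next statement $Z_j(\Pi)$ is regarded as a function of a point of $\bbR^k$.

\noindent{\bf Lemma 1.} {\it Let $X,\Xi\subset\bbR^k$ be finite and let $\cJ=\{j',j'+w,\dots,j''-w\}$. Suppose that an orthonormal basis is given for each $j\in\cJ$, and that the following hold for each $(j,r)$ in a set $\cS\subset\cJ\times\{1,\dots,k\}$:

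{\rm(a)} $Z_j(\Pi_r)$ takes at most $A_{j,r}$ values on the points $x\in X$ with prescribed $[x]_{j+w}$ and $Z_j(\Pi_{<r})$;

{\rm(b)} $Z_{-j-w}(\Pi_r)$ takes at most $A'_{j,r}$ values on the points $v\in\Xi$ with prescribed $[v]_{-j}$ and $Z_{-j-w}(\Pi_{>r})$.

\noindent Let $X^+$ be the union of the dyadic cubes of side $2^{j'}$ which meet $X$. If $\widehat g$ is supported within $C_02^{-j''}$ of $\Xi$, where $C_0\geq2$, then}
$$
\int_{X^+}|g|^2\leq C^{|\cJ|+1}\prod_{(j,r)\in\cS}\big(2^{-w}A_{j,r}A'_{j,r}\big)\,\|g\|_2^2,\qquad C=C(k,C_0).
$$

\noindent{\it Proof of Lemma 1:} Let $T_j$ be the supremum of $\int_{X^+\cap\sigma}|g|^2$ over dyadic cubes $\sigma$ of side $2^j$ and over $g$ of norm one with spectrum within $C_02^{-j}$ of $\Xi$. Then $T_{j'}\leq1$. For each such $\sigma$ let $\psi_\sigma$ be a translate and dilate of a fixed Schwartz function, with $|\psi_\sigma|\geq1$ on $\sigma$ and with spectrum in $B(0,2^{-j})$.

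Fix a cube of side $2^{j+w}$ and a function $g$ which compete in $T_{j+w}$. Let $\sigma$ run over the subcubes of side $2^j$ which meet $X$, and call their union $\Omega$. Split $g=\sum g_\omega$ according to the dyadic frequency cubes $\omega$ of side $2^{-j}$. Each $g\psi_\sigma$ has spectrum within $C_02^{-j}$ of $\Xi$, and for fixed $\sigma$ the spectra of the $g_\omega\psi_\sigma$ have bounded overlap. So
$$
\int_{X^+\cap\Omega}|g|^2\leq T_j\sum_\sigma\|g\psi_\sigma\|_2^2\lesssim T_j\sum_\omega\int|g_\omega|^2\sum_\sigma|\psi_\sigma|^2\lesssim T_j\sum_\omega\sup_z\int_{\Omega+z}|g_\omega|^2 .
$$
After splitting $g_\omega$ into $O(1)$ parts, we may assume that its spectrum lies within $O(2^{-j-w})$ of the part of $\Xi$ in a single dyadic cube of side $2^{-j}$.

Use the coordinates belonging to $j$, and let $(j,r)\in\cS$. By (a), on $\Omega+z$ the variable $x_r$ is confined to a set of measure $O(2^jA_{j,r})$ which depends only on $x_1,\dots,x_{r-1}$. By (b), on the spectrum of $g_\omega$ the variable $v_r$ is confined to a set of measure $O(2^{-j-w}A'_{j,r})$ which depends only on $v_{r+1},\dots,v_k$. Invert the Fourier transform in $v_1,v_2,\dots$ in turn, imposing the constraint on $x_r$ right after the $r$th step. The earlier steps do not disturb the constraint on $v_r$. By the Cauchy--Schwarz inequality, the $r$th step multiplies the squared $L^2$ norm by at most $O(2^{-w}A_{j,r}A'_{j,r})$. For $(j,r)\notin\cS$ use Plancherel's theorem instead. Thus
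$$
T_{j+w}\lesssim T_j\prod_{r:\,(j,r)\in\cS}2^{-w}A_{j,r}A'_{j,r}.
$$
Finally apply the resulting bound for $T_{j''}$, with $C_0+1$ in place of $C_0$, to each $g\psi_\sigma$ with $\sigma$ of side $2^{j''}$, and sum over $\sigma$. This proves the lemma.

\medskip
Next we pass to a limit. Fix a large integer $w_0$. For $J_1\in\{1,\dots,2N\}$ and $1\leq i\leq m$ put
$$
J_i=J_1+2(i-1)N,\qquad t_i^*=[t_0]_{J_i},\qquad\tau_i=2^{-J_i}(t_0-t_i^*),\qquad\bar\tau_i=[\tau_i]_{-w_0}.
$$
By the chain rule, the sum of $\rH(\bar\tau_i|\Theta_i,t_i^*)$ over all $J_1$ is at least $w_0\kappa_i-O(w_0^2)$. So we may fix $J_1$ with
\begin{equation}\label{offset}
N^{-1}\sum_i\kappa_i\leq\frac2{w_0}\sum_i\rH(\bar\tau_i|\Theta_i,t_i^*)+o(1).
\end{equation}
Along a subsequence, $J_i/N\to\rho_i\in[2i-2,2i]$. Let $\cI$ be the partition of $[0,2m]$ into intervals by the points of $\bbZ\cup(\rho_1+\bbZ)$. The reflection $\xi\mapsto\rho_i-\xi$ permutes the members of $\cI$ which lie in $[0,\rho_i]$.

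Put $t_0^*=t_0$, $\tau_0=0$, $Y_0=(y_0,0)$ and, for $i\geq1$,
$$
Y_i=\big(y_i+\nabla\Phi_{t_i^*-t_i}(v_i),\ 2^{J_i}v_i\big)\in\bbR^{2k}.
$$
From \eqref{near} we have $|v_i-v_n|\lesssim2^{-nN}$ for $n\leq i$. Summing the second relation in \eqref{near} over the levels then gives
\begin{equation}\label{flow}
Y_i=\big(y_0-\nabla\Phi_{t_0-t_i^*}(v_i),\ 2^{J_i}v_i\big)+O(2^{iN+o(N)}).
\end{equation}
We will use the following finitely many systems and intervals, where $I\in\cI$ and $1\leq n\leq m$. The last two columns name objects which Lemmas 2 and 3 will attach to them.
$$
\begin{array}{llcc}
\text{system}&\text{interval}&\text{function}&\text{filtration}\\[2pt]
(Y_i;t_i^*)&I\subset[i,2m],\ 0\leq i\leq m&b_i&B_i\\
(Y_i;t_{i-1}^*)&I\subset[i,2m],\ 1\leq i\leq m&\hat b_i&\hat B_i\\
(y_{n-1};t_{n-1},v_{n-1})&I\subset[n-1,n]&c&C\\
(y_{n-1};t^*_{n-1},v_{n-1})&I\subset[n-1,n]&\hat c&\hat C\\
(v_n;\Theta_0,\dots,\Theta_{n-1})&-I,\text{ where }I\subset[n-1,n]&\nu&V
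\end{array}
$$
For each of these systems with its interval $I'$, each power of two $w$, and each rational $\Pi$, put
$$
h^w(\Pi)=\frac1{wN|I'|}\sum_{j\in NI'}\iota_j^w(\Pi).
$$
These random variables, together with the $\tau_i$, $\bar\tau_i$, $v_i$ and $D_i/N$, are bounded and countable in number. Pass to a subsequence along which they converge jointly in distribution and along which the entropies used below, divided by $N$, converge. We keep the same names for the limits, except that the limit of $D_i/N$ is called $\delta_i$. The limits of $v_1,\dots,v_m$ are one point $v\in\operatorname{supp}\chi$. We write
$$
Q=Q_v,\qquad\pi_\tau(z,z')=z+Q(\tau)z',\qquad\pi_i=\pi_{\tau_i}.
$$

\noindent{\bf Lemma 2.} {\it The following hold almost surely.

{\rm(a)} If $\Pi$ is a real matrix and $\Pi^{(w)}=\Pi+O(2^{-w})$ are rational, then $h^w(\Pi^{(w)})$ converges as $w\to\infty$ to a number $h(W)$ which depends only on $W=\ker\Pi$. The function $h$ is lower semicontinuous, vanishes on the whole space, and satisfies
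\begin{gather*}
0\leq h(W_1)-h(W_2)\leq\dim(W_2/W_1)\quad\text{if }W_1\subset W_2,\\
h(W_1\cap W_2)+h(W_1+W_2)\leq h(W_1)+h(W_2).
\end{gather*}

{\rm(b)} Let $(Y;G)$ and $(Y';G')$ be systems with the same interval and with functions $h$ and $h'$, and suppose that $G$ determines $G'$. Let $A$ be a bounded random matrix which converges jointly with the variables above. Suppose that, for each $w$ and all but $o(N)$ of the relevant $j$, the differences between any two sample points with the same $G$ and $[Y]_{j+w}$ satisfy
\begin{equation}\label{linear}
|\Delta Y'-A\,\Delta Y|\lesssim2^j,
\end{equation}
with $A$ evaluated at the first point. Then, in the limit,}
\begin{equation}\label{compare}
h(A^{-1}W_1)-h(A^{-1}W_2)\leq h'(W_1)-h'(W_2)\quad\text{if }W_1\subset W_2 .
\end{equation}

\noindent{\it Proof of Lemma 2:} Suppose that $(F_j,X_j)$ is a sequence of pairs of random variables in which each $F$ determines all the preceding pairs. If $p_j(\cdot|F_j)$ are subprobability distributions, then $\prod p_j(X_j|F_j)2^{\iota(X_j|F_j)}$ has mean at most one. By Markov's inequality,
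$$
\sum\iota(X_j|F_j)\leq-\sum\log p_j(X_j|F_j)+\sqrt N
$$
with probability tending to one (this is Barron's inequality, \cite{Ba}).

Now let $(F_j',X_j')$ be any other pairs. Suppose that on some event $F_j$ leaves only $O(1)$ possibilities for $F_j'$, while $(F_j,F_j',X_j')$ leaves at most $T$ possibilities for $X_j$. Define $p_j$ by guessing $F_j'$ uniformly from its list, drawing $X_j'$ from its conditional law, and guessing $X_j$ uniformly from its list. Then on that event, outside a set of probability $o(1)$,
\begin{equation}\label{guess}
\sum\iota(X_j|F_j)\leq\sum\big(\iota(X_j'|F_j')+\log T+O(1)\big)+o(N).
\end{equation}

We apply \eqref{guess} with $j$ decreasing through a residue class modulo $w$, with $F_j=(G,[Y]_{j+w},Z_j(\Pi'))$ and with $X_j=Z_j(\Pi)$. Then we average over the classes and let $N\to\infty$. Writing $h^w(\Pi|\Pi')=h^w(\Pi,\Pi')-h^w(\Pi')$, we find that almost surely, for all $w$ and all rational $\Pi,\Pi',\Pi''$,
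\begin{align*}
&\text{(i)}&&h^w(\Pi)\leq h^w(\Pi')+O(1/w)\quad\text{if }\Pi=P\,\Pi'+O(2^{-w})\text{ for some matrix }P;\\
&\text{(ii)}&&0\leq h^w(\Pi|\Pi')\leq(\text{number of rows of }\Pi)+O(1/w);\\
&\text{(iii)}&&h^w(\Pi|\Pi',\Pi'')\leq h^w(\Pi|\Pi')+O(1/w);\\
&\text{(iv)}&&h^w(\Pi)\leq h^{w'}(\Pi)+O(1/w)\quad\text{if }w\leq w'.
\end{align*}
The constants depend only on the sizes and norms of the matrices. The choices of $F_j'$ and $X_j'$ for (i)--(iii) are evident. For (iv), group the scales into blocks $\{j_1,j_1+w,\dots,j_1+w'-w\}$. For $j$ in such a block take
$$
F_j'=\big(G,[Y]_{j_1+w'},[Z_{j_1}(\Pi)]_{j+w}\big),\qquad X_j'=[Z_{j_1}(\Pi)]_j.
$$
The terms $\iota(X_j'|F_j')$ in the block add up to at most $\iota_{j_1}^{w'}(\Pi)$, and one averages over $j_1$ modulo $w'$.

By (i) and (iv) the limit in (a) exists and depends only on $W$. They also show that $h(W)$ is the supremum of $h^w(\Pi)-C/w$ over all $w$ and all rational $\Pi$ at distance less than $2^{-w}$ from the orthogonal projection onto $W^\perp$. So $h$ is lower semicontinuous in $W$ and jointly measurable. The inequalities in (a) come from (ii) and (iii).

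For (b), fix rational matrices $A_0,\Pi,\Pi'$ and work on the event $\|A-A_0\|<2^{-w}$. By \eqref{linear} we may use \eqref{guess}, with $T=O(1)$, for
\begin{align*}
F_j&=\big(G,[Y]_{j+w},Z_j(\Pi'A_0)\big),&X_j&=Z_j(\Pi A_0),\\
F_j'&=\big(G',[Y']_{j+w},Z_j'(\Pi')\big),&X_j'&=Z_j'(\Pi),
\end{align*}
where $Z_j'$ refers to $Y'$. The event is open. So in the limit we have on it, almost surely,
$$
h^w(\Pi A_0|\Pi'A_0)\leq h'^{\,w}(\Pi|\Pi')+O(1/w).
$$
Now let $w\to\infty$, with $A_0,\Pi,\Pi'$ within $2^{-w}$ of $A$ and of matrices with kernels $W_1$ and $W_2$. This proves the lemma.

\noindent{\bf Lemma 3.} {\it Let $h$ be as in Lemma 2, and for $s\in\bbR$ let $F(s)$ minimize $h(W)+s\dim W$. Then $F(s)$ decreases with $s$, is the whole space for $s<0$, and is $0$ for $s>1$. Also
\begin{equation}\label{mass}
h(0)=\int_0^1\dim F(s)\,ds .
\end{equation}
If $F$ is one of $F(s)$, $F(s-)$, $F(s+)$, then for every $W$
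\begin{align}
h(W\cap F)-h(W)&\leq s\dim\big(W/(W\cap F)\big),\label{HN1}\\
h(W)-h(W+F)&\geq s\dim\big((W+F)/W\big).\label{HN2}
\end{align}
If \eqref{compare} holds, then $AF(s)\subset F'(s)$ for all but finitely many $s$.}

\noindent{\it Proof of Lemma 3:} Let $F$ be a minimizer for $s$. By submodularity the left side of \eqref{HN1} is at most $h(F)-h(W+F)$, and that of \eqref{HN2} is at least $h(W\cap F)-h(F)$. Minimality then gives both inequalities.

Assume \eqref{compare} and let $s'<s$. Take $W_1=F'(s')$ and $W_2=W_1+AF(s)$, so that $A^{-1}W_2=A^{-1}W_1+F(s)$. By \eqref{HN2}, \eqref{compare} and the minimality of $W_1$,
$$
s\dim(W_2/W_1)\leq s'\dim(W_2/W_1).
$$
Hence $AF(s)\subset F'(s')$. The case $A=\mathrm{Id}$, $h=h'$ shows that $F$ decreases. So it has finitely many jumps, which gives the last assertion, and $F(s\pm)$ are minimizers for $s$. The values of $F$ for $s<0$ and $s>1$ are clear. Finally, the minimum is a concave function of $s$ with derivative $\dim F(s)$, equal to $0$ at $s=0$ and to $h(0)$ at $s=1$. This gives \eqref{mass} and proves the lemma.

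\medskip
Because $h$ is measurable and lower semicontinuous, these filtrations depend measurably on the sample point. We write them as $B_i(I,s)$, $C(I,s)$, $V(I,s)$, and so on, and drop the arguments when they agree on both sides of a relation. For all but finitely many $s$ we have
\begin{equation}\label{incl}
\hat B_i\subset B_i,\qquad\hat C\subset C,\qquad\pi_i\hat B_i\subset\pi_{i-1}B_{i-1},\qquad\hat C\subset\pi_{n-1}B_{n-1},
\end{equation}
and
\begin{equation}\label{bush}
(-Q(\tau_i)z,z)\in B_i(\rho_i-I,s)\quad\text{if }z\in V(I,s)\text{ and }I\subset[0,\rho_i-i].
\end{equation}
To check these it is enough, by Lemmas 2 and 3, to check \eqref{linear}. The first two inclusions use $A=\mathrm{Id}$, and the fourth uses $Az=(z,0)$.

For the third, write $Y_i=(z,z')$. By \eqref{flow} the first component of $Y_{i-1}$ is
$$
z+\nabla\Phi_{t_{i-1}^*-t_i^*}(2^{-J_i}z')+O(2^{iN+o(N)}),
$$
and the second is $2^{-2N}z'+O(2^{iN})$ (or $0$, if $i=1$). On a cube of side $2^{j+w}$ the error made in linearizing is $O(\min(2^{2j+2w-J_i},2^{J_i}))$. This is $O(2^j)$ unless $J_i-2w<j<J_i$. So \eqref{linear} holds, with limit matrix $A=(\pi_i,0)$.

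For \eqref{bush}, let $I\subset[n-1,n]$, so that $n\leq i$. Replace $v_n$ by $Y=2^{J_i}v_n$. Up to $o(N)$ scales, this just moves the interval $-I$ to $\rho_i-I$. Given $\Theta_0$, \eqref{flow} expresses $Y_i$ as a function of $Y$ with error $O(2^{J_i-nN}+2^{iN+o(N)})$. Linearizing as before gives \eqref{linear}, with limit $Az=(-Q(\tau_i)z,z)$.

For $I\in\cI$ with $I\subset[m,2m]$ we set $C=0$ and $V=\bbR^k$. For $\xi\in I\in\cI$ define
$$
C^*(\xi,s)=C(I,s)+\sum_{i\leq m:\ I\subset[i,2m]}\pi_iB_i(I,s),\qquad U(\xi,s)=V(I,s)\cap C^*(\xi,1-s)^\perp .
$$
The subspaces $U$ will produce the weights $\alpha_a$. We claim that
\begin{equation}\label{budget}
\bbE\int_0^{2m}\!\!\int_0^1\operatorname{codim}U(\xi,s)\,ds\,d\xi\leq\lim N^{-1}\Lambda .
\end{equation}

To prove \eqref{budget} we first estimate $C^*$. By \eqref{incl},
$$
\dim C^*\leq\dim B_0+\sum_{i\geq1}(\dim B_i-\dim\hat B_i)+(\dim C-\dim\hat C),
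$$
where only the terms defined for $I$ occur. Integrate this by means of \eqref{mass}. For any of our systems the means of the $\iota_j^w(\mathrm{Id})$ telescope, so that for an interval $[\xi,\xi']$
$$
(\xi'-\xi)\,\bbE\,h(0)=\lim N^{-1}\rH\big([Y]_{\lfloor\xi N\rfloor}\,\big|\,G,[Y]_{\lfloor\xi'N\rfloor}\big).
$$
Since $Y_i$ is a function of $(\Theta_i,t_i^*)$, it follows that $\bbE\iint\dim C^*$ is at most the limit of
$$
N^{-1}\Big(H_0+\sum_{i=1}^m\big[\rI(\Theta_i;t_{i-1}^*|t_i^*)+\rI(\Theta_{i-1};t_{i-1}^*|L_i)\big]\Big).
$$
Each of $t_{i-1}^*,t_{i-1},t_i^*,t_i$ determines the next, and $\Theta_i$ depends on the earlier packets only through $K_i$. Hence
\begin{align*}
\rI(\Theta_i;t_{i-1}^*|t_i^*)&=\rI(\Theta_i;t_{i-1}|t_i^*)+\rI(\Theta_i;t_{i-1}^*|t_{i-1})\\
&\leq\rI(\Theta_i;t_{i-1}|t_i^*)+\rI(L_i;t_{i-1}^*|t_{i-1})+o(N).
\end{align*}
So the $i$th bracket is at most $\rI(\Theta_i;t_{i-1}|t_i^*)+\rI(\Theta_{i-1};t_{i-1}^*|t_{i-1})+o(N)$. The second term vanishes for $i=1$, and $\rI(\Theta_i;t_{i-1}|t_i^*)+\rI(\Theta_i;t_i^*|t_i)=M_i$. Therefore
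\begin{equation}\label{Cbound}
\bbE\iint\dim C^*\,ds\,d\xi\leq\lim N^{-1}\Big(H_0+\sum M_i\Big).
\end{equation}

The rest of \eqref{budget} comes from an uncertainty principle. Fix $n\leq m$. For each $I\in\cI$ in $[n-1,n]$ take any complete flag $0=W_0\subset\dots\subset W_k=\bbR^k$, and put
$$
c_r(I)=c(W_r^\perp)-c(W_{r-1}^\perp),\qquad\nu_r(I)=\nu(W_{r-1})-\nu(W_r).
$$
We will show that almost surely, for all choices of the flags,
\begin{equation}\label{UP}
\sum_{I\subset[n-1,n]}|I|\sum_{r=1}^k\big(1-c_r(I)-\nu_r(I)\big)_+\leq\delta_n .
\end{equation}

Return to finite $N$. Fix $w\geq2$, and let $\cJ$ be a residue class modulo $w$ in $[(n-1)N,nN-w]$. For each $I$ fix a rational orthonormal basis, a set $\Sigma_I\subset\{1,\dots,k\}$, and a closed rational interval $I^\circ$ in the interior of $I$. Let $\cS$ consist of the pairs $(j,r)$ with $j\in\cJ\cap NI^\circ$ and $r\in\Sigma_I$ for some $I$. Put
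$$
\mathsf p=\sum_{\cS}\iota_j^w(\Pi_r|\Pi_{<r}),\qquad\mathsf f=\sum_{\cS}\iota_{-j-w}^w(\Pi_r|\Pi_{>r}),
$$
the first sum being formed for the system of $c$ and the second for that of $\nu$.

Fix $K_n$, and with it $\cX$ and $\cV$. Because $K_n$ records the quantities \eqref{stats}, $\mathsf p$ is within $o(N)$ of its maximum $\mathsf p^*$ everywhere on $\cX$. Also $\mathsf f$ is a function on $\cV$. For $L>0$ let
$$
\cV'=\{\Theta\in\cV:\ \mathsf p^*+\mathsf f+D_n\leq w|\cS|-L\}.
$$
Sort the elements of $\cX$, and those of $\cV'$, according to the integer parts of the individual terms of $\mathsf p$ and $\mathsf f$. There are $O(N/w)$ terms, nonnegative and with sum $O(N)$, so there are $2^{O(N\log w/w)}$ sorts. A conditional distribution has at most $2^b$ atoms of mass at least $2^{-b}$. So the positions $X$ of a sort in $\cX$ and the frequencies $\Xi$ of a sort in $\cV'$ satisfy the hypotheses of Lemma 1 with
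$$
\prod_{\cS}2^{-w}A_{j,r}A'_{j,r}\leq2^{-D_n-L+2|\cS|}.
$$

Let $f_1$ be a combination of the $\varphi_\Theta$ from that sort in $\cV'$, with coefficients of $\ell^2$ norm one, and put $g=Ef_1(\cdot,t_{n-1})$. Then $\|g\|_2\leq1$ and $\widehat g$ is supported within $O(2^{-nN})$ of $\Xi$. If $\Theta'=(t_{n-1},y',v_{n-1})$, then Plancherel's theorem and the Cauchy--Schwarz inequality give
$$
|\langle f_1,\varphi_{\Theta'}\rangle|^2\lesssim\int|g(x)|^2\,\big|\widehat\varphi\big(2^{-(n-1)N}(x-y')\big)\big|\,dx.
$$
The sum of these over $y'\in X$ is $\lesssim\sup_z\int_{X^++z}|g|^2$, and Lemma 1 applies to the translates of $g$. Summing over all pairs of sorts shows that the square of the norm in \eqref{opnorm} is at most $2^{-D_n-L+O(N\log w/w)}$.

If $L$ is a large multiple of $N\log w/w$, then \eqref{opnorm} forces $|\cV'|/|\cV|\to0$. Thus, with probability tending to one,
$$
w|\cS|-\mathsf p-\mathsf f\leq D_n+O(N\log w/w).
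$$
Average this over the residue classes. The sums in $\mathsf p$ and $\mathsf f$ only increase if $I^\circ$ is replaced there by $I$. Now let $N\to\infty$, then let $I^\circ$ increase to $I$, and then let $w\to\infty$. Rational orthonormal bases are dense and the $\Sigma_I$ are arbitrary, so Lemma 2(a) gives \eqref{UP}.

We apply \eqref{UP} to particular flags. For a given $I$ the spaces $X(s)=V(s)\cap C(1-s)^\perp$ decrease from $\bbR^k$ to $0$, with jumps in $[0,1]$. At each jump $s$ insert $Z=V(s-)\cap C((1-s)-)^\perp$ between $X(s+)$ and $X(s-)$, and refine the resulting chain to a complete flag. We have
$$
X(s+)=Z\cap V(s+),\qquad Z^\perp=X(s-)^\perp+C((1-s)-).
$$
By \eqref{HN1}, the average of $\nu_r$ over the steps from $X(s+)$ to $Z$ is at most $s$. By \eqref{HN2}, the average of $1-c_r$ over the steps from $Z$ to $X(s-)$ is at most $s$. Summing over all steps gives
$$
k-c(0)=\sum_r(1-c_r)\leq\int_0^1\dim X(s)\,ds+\sum_r(1-c_r-\nu_r)_+ .
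$$
Since $C\subset C^*$, we also have
$$
\operatorname{codim}U(\xi,s)\leq\operatorname{codim}X(s)+\dim C^*(\xi,1-s)-\dim C(1-s).
$$
Together with \eqref{mass} these give
$$
\int_0^1\operatorname{codim}U\,ds\leq\int_0^1\dim C^*\,ds+\sum_r(1-c_r-\nu_r)_+ .
$$
For $\xi>m$ the same holds without the last sum. So \eqref{budget} follows from \eqref{Cbound} and \eqref{UP}.

We turn to the weights $\beta_j$. For $1\leq i\leq m$ let $\mathcal B_i$ be the collection of the $O(1)$ subspaces $B_i(I,s\pm)$. For $\tau\in\bbR^l$ let $S_i(\tau)$ be the space of all $u\in\bbR^l$ such that
\begin{equation}\label{tangent}
Q(u)z\in\pi_\tau B\quad\text{whenever }B\in\mathcal B_i\text{ and }(-Q(\tau)z,z)\in B .
\end{equation}
Put $S_i=S_i(\tau_i)$.

\noindent{\bf Lemma 4.} {\it $\displaystyle\limsup_{N\to\infty}\rH(\bar\tau_i|\Theta_i,t_i^*)\leq w_0\,\bbE\dim S_i+O(1)$.}

\noindent{\it Proof of Lemma 4:} Let $\mathbf b$ consist of $v_i$ and all the $h^w(\Pi)$ formed from the system $(Y_i;t_i^*)$. For finite $N$ it is a function of $(\Theta_i,t_i^*)$. Conditioning on finite partitions of the range of $\mathbf b$ whose boundaries are null in the limit, and then refining them, we see that the left side is at most $\rH(\bar\tau_i|\mathbf b)$ computed in the limit. In the limit $\mathbf b$ determines $Q$ and $\mathcal B_i$.

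With $\mathbf b$ fixed, the set $\{\tau\in[0,1]^l:\dim S_i(\tau)=r\}$ is semialgebraic of bounded complexity. Its dimension is at most $r$. For otherwise it would contain a smooth manifold of dimension greater than $r$ on which $\pi_\tau|_B$ has constant rank for every $B\in\mathcal B_i$. Along a curve in this manifold with velocity $u$, any element $(-Q(\tau)z,z)$ of $B\cap\ker\pi_\tau$ extends to a smooth section $\zeta$ of $B\cap\ker\pi_\tau$. Differentiating $\pi_\tau\zeta=0$ gives $Q(u)z=-\pi_\tau\dot\zeta\in\pi_\tau B$. So the tangent space would lie in $S_i(\tau)$, which is impossible.

A semialgebraic subset of the unit cube of bounded complexity and of dimension at most $r$ can be covered by $O(\epsilon^{-r})$ balls of radius $\epsilon$ (\cite{YC}, Chapter 5). Hence $\bar\tau_i$ takes $O(2^{rw_0})$ values once $\mathbf b$ and $r=\dim S_i$ are given. This proves the lemma.

\medskip
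It remains to compare the $S_i$ with the $U(\xi,s)$. We will show that almost surely
\begin{equation}\label{algebra}
2\sum_{i=1}^m\dim S_i\leq4l+\gamma(Q)\int_0^{2m}\!\!\int_0^1\operatorname{codim}U(\xi,s)\,ds\,d\xi .
\end{equation}
Choose a basis of $S_m$, extend it by vectors of $S_{m-1}$ to a basis of $S_m+S_{m-1}$, and so on, ending with $S_0:=\bbR^l$. This gives a basis $u_1,\dots,u_l$ with $u_j\in S_{i_j}$ and $\sum_ji_j\geq\sum_{i\geq1}\dim S_i$.

For $i\geq1$ let $\sigma_i$ be the involution of $[0,2m]\times[0,1]$ which sends $(\xi,s)$ to $(\rho_i-\xi,1-s)$ if $\xi\leq\rho_i$ and fixes the other points. Let $\sigma_0$ be the identity. If $u\in S_i$ and $0<\xi<\rho_i-i$, then \eqref{bush} and \eqref{tangent} give $Q(u)U(\xi,s)\subset C^*(\rho_i-\xi,s)$ for almost every $(\xi,s)$. In other words,
\begin{equation}\label{orth}
Q(u)\,U(\xi,s)\perp U(\sigma_i(\xi,s)).
\end{equation}
As $Q(u)$ is symmetric, \eqref{orth} also holds for $i<\xi<\rho_i$. So it holds on a set of measure $2(\rho_i-i)_+\geq(2i-4)_+$.

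The positive definite $k$ by $k$ matrices, with their usual invariant metric, form a Hadamard manifold $\mathcal P$. A finitely supported probability measure on a Hadamard manifold has a barycenter, the point which minimizes the mean squared distance. The value of a continuous geodesically convex function at the barycenter is at most its mean (\cite{St}). On $\mathcal P\times\mathcal P$ the barycenter is the pair of barycenters of the marginals. The geodesics of $\mathcal P$ have the form $r\mapsto Ae^{rH}A^T$ with $H$ symmetric. So $\log\det P$ is affine and, by the three lines theorem, the functions $\log\|P^{\pm1}\|$ and $\log\|P^{1/2}Q(u)P'^{1/2}\|$ are convex.

For $0<\delta<1$ let $P(\xi,s)$ act as $1$ on $U(\xi,s)$ and as $\delta^2$ on its orthogonal complement. Let $P$ be the barycenter of these matrices with respect to $d\xi\,ds/2m$. Since $\sigma_i$ preserves this measure, the pairs $(P(\xi,s),P(\sigma_i(\xi,s)))$ have barycenter $(P,P)$. The norm of $P(\xi,s)^{1/2}Q(u_j)P(\sigma_{i_j}(\xi,s))^{1/2}$ is $O(\delta)$ where \eqref{orth} holds and $O(1)$ everywhere. Consequently
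$$
\|P^{1/2}Q(u_j)P^{1/2}\|=O(\delta^{\beta_j}),\qquad\beta_j=\frac{(2i_j-4)_+}{2m}.
$$
Moreover $P^{1/2}$ has orthonormal eigenvectors $e_a$ with eigenvalues $\delta^{\alpha_a}$, where
$$
0\leq\alpha_a\leq1,\qquad\sum\alpha_a=\frac1{2m}\iint\operatorname{codim}U .
$$
Thus $e_a\cdot Q(u_j)e_b=O(\delta^{\beta_j-\alpha_a-\alpha_b})$. Let $\delta\to0$ along a sequence for which the $e_a$ and $\alpha_a$ converge. The limits satisfy \eqref{weights}, so $\sum\beta_j\leq\gamma(Q)\sum\alpha_a$. This gives \eqref{algebra}.

Since $\gamma(Q)\leq\Gamma$, we may combine \eqref{offset}, Lemma 4, \eqref{algebra} and \eqref{budget} to obtain, along our subsequence,
$$
\lim N^{-1}\sum\kappa_i\leq2\sum\bbE\dim S_i+O(1/w_0)\leq4l+\Gamma\lim N^{-1}\Lambda+O(1/w_0).
$$
For $w_0$ large this is \eqref{main}, and the proof is complete.

\begin{thebibliography}{GOZZ}

\bibitem[BL]{BL} J.-G. Bak and S. Lee, {\it Restriction of the Fourier transform to a quadratic surface in $\bbR^n$}, Math. Z. {\bf 247} (2004).

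\bibitem[Ba]{Ba} A. R. Barron, {\it Logically smooth density estimation}, Ph.D. thesis, Stanford University, 1985.

\bibitem[BCCT]{BCCT} J. Bennett, A. Carbery, M. Christ, and T. Tao, {\it The Brascamp--Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. {\bf 17} (2008).

\bibitem[BD]{BD} J. Bourgain and S. Dyatlov, {\it Spectral gaps without the pressure condition}, Ann. of Math. {\bf 187} (2018).

\bibitem[CMP]{CMP} Z. Cao, C. Miao, and Y. Pang, {\it Sharp restriction estimates for some degenerate higher codimensional quadratic surfaces}, arXiv:2404.09020.

\bibitem[C]{C} M. Christ, {\it Restriction of the Fourier transform to submanifolds of low codimension}, Ph.D. thesis, University of Chicago, 1982.

\bibitem[DMV]{DMV} S. Dendrinos, A. Mustata, and M. Vitturi, {\it A restricted $2$-plane transform related to Fourier restriction for surfaces of codimension $2$}, arXiv:2209.15530.

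\bibitem[DJ]{DJ} S. Dyatlov and L. Jin, {\it Resonances for open quantum maps and a fractal uncertainty principle}, Comm. Math. Phys. {\bf 354} (2017).

\bibitem[F]{F} H. Flanders, {\it On spaces of linear transformations with bounded rank}, J. London Math. Soc. {\bf 37} (1962).

\bibitem[Gr]{Gr} A. Greenleaf, {\it Principal curvature and harmonic analysis}, Indiana Univ. Math. J. {\bf 30} (1981).

\bibitem[G1]{G1} P. T. Gressman, {\it On the Oberlin affine curvature condition}, Duke Math. J. {\bf 168} (2019).

\bibitem[G2]{G2} P. T. Gressman, {\it Local curvature of maximally nondegenerate Radon-like transforms}, arXiv:2303.03325.

\bibitem[G3]{G3} P. T. Gressman, {\it Generalized sublevel estimates for form-valued functions and related results for Radon-like transforms}, arXiv:2407.18860.

\bibitem[GOZZ]{GOZZ} S. Guo, C. Oh, R. Zhang, and P. Zorin-Kranich, {\it Decoupling inequalities for quadratic forms}, Duke Math. J. {\bf 172} (2023).

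\bibitem[HN]{HN} G. Harder and M. S. Narasimhan, {\it On the cohomology groups of moduli spaces of vector bundles on curves}, Math. Ann. {\bf 212} (1975).

\bibitem[HS]{HS} M. Hochman and P. Shmerkin, {\it Local entropy averages and projections of fractal measures}, Ann. of Math. {\bf 175} (2012).

\bibitem[IM]{IM} I. A. Ikromov and D. M\"uller, {\it Fourier restriction for hypersurfaces in three dimensions and Newton polyhedra}, Princeton University Press, 2016.

\bibitem[M]{M} G. Mockenhaupt, {\it Bounds in Lebesgue spaces of oscillatory integral operators}, Habilitationsschrift, Universit\"at Siegen, 1996.

\bibitem[O1]{O1} D. M. Oberlin, {\it Convolution estimates and model surfaces of low codimension}, arXiv:0706.3217.

\bibitem[O2]{O2} D. M. Oberlin, {\it Convolution and restriction estimates for a $3$-surface in $\bbR^5$}, J. Fourier Anal. Appl. {\bf 10} (2004).

\bibitem[O3]{O3} D. M. Oberlin, {\it Affine dimension: measuring the vestiges of curvature}, Michigan Math. J. {\bf 51} (2003).

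\bibitem[S]{Stein} E. M. Stein, {\it Harmonic analysis}, Princeton University Press, 1993.

\bibitem[St]{St} K.-T. Sturm, {\it Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. {\bf 338} (2003).

\bibitem[T]{T} P. A. Tomas, {\it A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. {\bf 81} (1975).

\bibitem[YC]{YC} Y. Yomdin and G. Comte, {\it Tame geometry with application in smooth analysis}, Lecture Notes in Math. {\bf 1834}, Springer, 2004.

\end{thebibliography}

\end{document}
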